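# Eulerian digraphs decompose into linearly many cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every Eulerian digraph on $n$ vertices can be partitioned into $O(n)$ directed cycles. This was conjectured by Bienia and Meyniel, by Dean, and by Bollobás and Scott. The best previous bound was $O(n\log\Delta)$. Our theorem implies the Bollobás–Scott conjecture on long cycles in Eulerian digraphs, and it determines the path number of every digraph up to an additive $O(n)$. It also gives a new proof of the Erdős–Gallai cycle decomposition conjecture.

## 1. Introduction

Digraphs are finite and have no loops or parallel edges. Two opposite edges are allowed, and form a cycle. Paths and cycles are directed and do not repeat vertices. A digraph is *Eulerian* if $d^+(v)=d^-(v)$ for every vertex $v$. We do not require it to be connected.

Erdős and Gallai conjectured that every $n$-vertex graph decomposes into $O(n)$ cycles and edges. Conlon, Fox and Sudakov [5] proved the bound $O(n\log\log n)$, and Bucić and Montgomery [4] proved $O(n\log^* n)$. The conjecture was recently settled by Kim [8] and, independently, by OpenAI [11].

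The directed version is stronger. Bienia and Meyniel [2], Dean [6], and Bollobás and Scott [3] conjectured that every Eulerian digraph decomposes into $O(n)$ cycles. The best known bound is $O(n\log\Delta)$, where $\Delta$ is the maximum degree, due to Knierim, Larcher, Martinsson and Noever [9].

Bollobás and Scott also made the weaker conjecture that an Eulerian digraph with $m$ edges has a cycle of length $\Omega(m/n)$. The known bounds are $\Omega(\max\{\sqrt{m/n},\,m^2/n^3\})$ from [7] and $\Omega(m/(n\log\Delta))$ from [9]. The corresponding statement for paths was recently proved in [10] and [13]. Both papers note that the cycle problem remains open.

We prove both conjectures.

**Theorem 1.** *There is an absolute constant $C$ such that the edges of every Eulerian digraph on $n$ vertices can be partitioned into at most $Cn$ cycles.*

Let $\operatorname{pn}(D)$ be the least number of paths that partition the edges of $D$, and let $\operatorname{ex}(D)=\frac12\sum_v|d^+(v)-d^-(v)|$. Always $\operatorname{pn}(D)\ge\operatorname{ex}(D)$. Pullman conjectured that equality holds for every orientation of a $d$-regular graph with $d$ odd. Patel and Yıldız [12] proved this for random regular graphs and for graphs of girth at least $200d^2$. For general digraphs, [9] gives $\operatorname{pn}(D)\le \operatorname{ex}(D)+O(n\log\Delta)$.

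**Corollary 2.**

1. *Every Eulerian digraph with $n$ vertices and $m\ge1$ edges has a cycle of length at least $m/(Cn)$.*
2. *Every $n$-vertex digraph satisfies $\operatorname{ex}(D)\le\operatorname{pn}(D)\le\operatorname{ex}(D)+2Cn$. If $d^+(v)\ne d^-(v)$ for all $v$, then $\operatorname{pn}(D)\le(4C+1)\operatorname{ex}(D)$.*
3. *(Known from [8, 11].) Every $n$-vertex graph decomposes into $O(n)$ cycles and edges.*

*Proof.* Part 1 follows by averaging. For part 2, write $D$ as the edge-disjoint union of an Eulerian digraph and an acyclic digraph. The acyclic part decomposes into $\operatorname{ex}(D)$ paths [1], and every cycle splits into two paths. Under the extra hypothesis, $\operatorname{ex}(D)\ge n/2$. For part 3, delete a forest to make all degrees even, and take an Eulerian orientation. ∎

Thus Pullman's conjecture holds up to an absolute constant factor, with no assumption on girth or regularity. We do not prove its exact form, and we make no attempt to optimise $C$.

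**Method.** We first bound the weight of an optimal *fractional* cycle decomposition. By duality, we must bound the total of an edge weighting in which every cycle has weight at most $1$. We label the vertices at random and use the labels to build an auxiliary network with no negative closed walk. The Eulerian condition bounds the total weight by the influence that the label of a vertex has on the distances to its neighbours. We then bound this influence by comparing the distances for two values of a parameter.

To round the fractional result, we delete random cycles so that each edge disappears at rate $1$. This takes time of order $\log n$. However, the digraph becomes locally sparse as the process runs, and our fractional bound improves fast enough that its integral over time is $O(n)$.

The random labels are in the spirit of the averaging arguments in recent work on the Erdős–Sós conjecture [10, 13]. We also use two standard ideas: expressing influence as a derivative, as in the Margulis–Russo formula, and ball growing in a metric. The proof of Theorem 1 relies only on linear programming duality and standard probability.

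**Notation.** We write $a\lesssim b$ or $a=O(b)$ if $a$ is at most an absolute constant times $b$. For a function $w$ on edges and an edge set $F$, put $w(F)=\sum_{e\in F}w(e)$. For a pseudometric $\tau$ on the vertices, put $\tau(F)=\sum_{uv\in F}\tau(u,v)$.

## 2. The two main steps

We first define our measure of local density. Informally, we will bound the influence of a set $Z$ of neighbours of $v$ by moving the point of observation from $v$ to a nearby vertex $o$. Many vertices can then share the cost of one observer.

Let $D=(V,E)$ be a digraph. A *request* $(v,Z,o,k,\lambda)$ consists of a vertex $v$, a set $Z\subseteq N^+(v)$, an *observer* $o\in V$, a real number $k\ge\max(1,|Z|)$, and a *weight* $\lambda\ge0$.

A *scheme* for $F\subseteq E$ is a finite family of requests with the following property. For each edge $vz$, the requests at $v$ with $z\in Z$ have total weight $1$ if $vz\in F$, and total weight $0$ otherwise. Let $m(o,z)$ be the total weight of the requests with observer $o$ and with $z\in Z$. The *price* of the scheme with respect to a pseudometric $\tau$ on $V$ is

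$$
\sum_{o\in V}\max_{z\ne o}m(o,z)\;+\sum_{(v,Z,o,k,\lambda)}\lambda\left(k^{2/3}\tau(v,o)+k^{-2/3}\right).
$$

Price is subadditive under unions of families. A *trivial request* $(v,Z,v,|Z|,1)$, with $Z\neq\emptyset$, has price at most $2$.

For $0<\eta\le1$, define

$$
\rho^+(D,\eta)=\sup_\tau\Big(\inf_{\mathcal S}\operatorname{price}_\tau(\mathcal S)-\eta\,\tau(E)\Big),
$$

where $\mathcal S$ ranges over the schemes for $E$. Define $\rho^-(D,\eta)$ in the same way for the reverse of $D$, and put $\rho=\rho^++\rho^-$. Then $0\le\rho\le4|V|$. Finally, put

$$
\kappa(D)=\sum_{j\ge0}4^{-j}\rho(D,2^{-j}).
$$

Since $\rho$ is nonincreasing in $\eta$,

$$
\rho(D,\eta)\le4\eta^{-2}\kappa(D).\tag{1}
$$

A *fractional cycle decomposition* assigns nonnegative weights to the cycles so that the cycles through each edge have total weight exactly $1$.

**Proposition 3.** *Every Eulerian digraph $D$ has a fractional cycle decomposition of total weight $O(\kappa(D))$.*

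Fix a fractional cycle decomposition of every spanning Eulerian subdigraph of $D$. The associated *removal process* $(D_t)_{t\ge0}$ is the following continuous-time Markov chain. It starts at $D_0=D$. In each state, the edge set of each cycle is deleted at a rate equal to the weight of that cycle in the chosen decomposition of the state.

**Proposition 4.** *For every removal process on $n$ vertices and every $0<\eta\le1$,*

$$
\int_0^\infty\mathbb E\,\rho^+(D_t,\eta)\,dt\lesssim n\big(1+\log(1/\eta)\big).
$$

*Proof of Theorem 1.* Run the removal process with the decompositions given by Proposition 3. Almost surely it reaches the edgeless digraph, and then the deleted cycles partition $E$. Their expected number is the expected integral of the total jump rate, so it is $O\big(\int_0^\infty\mathbb E\kappa(D_t)\,dt\big)$. Apply Proposition 4 to this process and to the process with all edges reversed. The expected number of cycles is then $O\big(n\sum_j4^{-j}(1+j)\big)=O(n)$. ∎

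## 3. Proof of Proposition 3

### 3.1 The dual problem

By linear programming duality, the least weight of a fractional cycle decomposition is the maximum of $w(E)$ over all $w:E\to\mathbb R$ such that $w(Q)\le1$ for every cycle $Q$. Fix an optimal $w$. Then $w(E)\ge0$.

Let $E'$ be the edge set of an Eulerian subdigraph of maximum $w$-weight. Reverse the edges of $E'$ and negate their weights. By maximality, the resulting multidigraph has no cycle of positive weight. Hence there is $\pi:V\to\mathbb R$ such that $w(uv)+\pi(u)-\pi(v)$ is nonnegative for $uv\in E'$ and nonpositive for $uv\in E\setminus E'$. Replace $w$ by this function. This changes neither $w(E)$ nor the weight of any cycle.

Write $w=g-\ell$, where $g\ge0$ is supported on $E'$ and $\ell\ge0$ is supported on $E\setminus E'$. Every edge of $E'$ lies on a cycle inside $E'$, so $g\le 1$. Thus

$$
0\le g\le1,\qquad \ell(E)\le g(E),\qquad g(Q)\le1+\ell(Q)\ \text{ for every cycle }Q.\tag{2}
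$$

It suffices to prove that $g(E)\lesssim\kappa(D)$.

### 3.2 A network with no negative closed walk

Put $q=32$, and let $c\in[3,4]$ be a parameter. Give each vertex $u$ a *label* $(\sigma_u,\xi_u,b_u)\in\mathbb Z_q\times[0,1]^2$. We call these coordinates its *colour*, *toll* and *level*.

A *state* is a pair $(u,i)\in V\times\mathbb Z_q$, and $i$ is its *phase*. There are three kinds of *move* between states.

* A *turn* goes from $(u,i)$ to $(u,i+1)$ and costs $c/q$.
* A *step* along an edge $uv$ goes from $(u,i)$ to $(v,i)$. If $\sigma_u=i$, it costs $\ell(uv)+c\xi_u$. Otherwise it is called *wrong* and costs $\ell(uv)+c$.
* Let $P$ be a path from $u$ to $v$, possibly of length $0$. Its *tails* are its vertices other than $v$. If all its tails have colour $i$, there is a *run* of colour $i$ along $P$. It goes from $(u,i-1)$ to $(v,i+1)$ and costs
$$
\ell(P)+c\sum_{z\text{ tail}}\xi_z+\frac{2c}{q}+6\max_{z\text{ tail}}b_z-\min(g(P),1).
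$$
An empty maximum is $0$. The term $\min(g(P),1)$ is the *reward* of the run.

A *route* is a sequence of consecutive moves. To *flatten* a run is to replace it by a turn, the steps along $P$, and another turn. This raises the cost by at most $1-6\max b_z$.

**Lemma 5.** *Every closed route has nonnegative cost.*

*Proof.* The *winding number* of a closed route is its total phase advance divided by $q$. Replace each wrong step by a step in the correct phase together with $q$ turns. Let $\omega$ be the winding number of the new route, let $\Lambda$ be the total $\ell$-weight of its edge traversals, and let $W$ be its total reward. The original cost is at least $\Lambda+3\omega-W$. If $\omega=0$, there are no runs and $W=0$. So it suffices to prove that every closed route with no wrong steps and with $\omega\ge1$ satisfies

$$
W\le\Lambda+3\omega-2.
$$

We use induction on the number of edge traversals. If no two traversals have the same tail, then either there are none or they form a cycle. In this case $W\le\Lambda+1$ by (2).

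Otherwise, take two traversals with the same tail $u$. They belong to different moves, because runs follow paths. Flatten whichever of these two moves are runs, which loses reward at most $2$. Both traversals now start at the state $(u,\sigma_u)$. Cut the route at these two points into two closed routes, each with fewer traversals.

If both have positive winding number, induction gives $W\le2+\Lambda+3\omega-4$. If one has winding number $0$, then nothing was flattened, since a flattened run would put a turn into each part. The part with winding number $0$ has no reward, and we apply induction to the other part. ∎

### 3.3 Potentials

Choose a root $r$ in each component of $D$, and call the states $(r,0)$ *initial*. Since $D$ is Eulerian, its components are strongly connected. So every state can be reached from an initial state.

Let $\Theta$ be the disjoint union of $\Theta_0=\mathbb Z_q$ and $\Theta_1=\mathbb Z_q\times[0,1)$. Write $i(\theta)$ for the $\mathbb Z_q$-coordinate of $\theta\in\Theta$. Define $f_c(v,\theta)$ as follows.

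* If $\theta=i\in\Theta_0$, it is the least cost of a route from an initial state to $(v,i)$.
* If $\theta=(i,s)\in\Theta_1$, it is the least cost of a route from an initial state to $(v,i+1)$ whose last move is a run, where the reward of this *final run* is changed to $\min(g(P),s)$.

The *body* of the route is the whole route in the first case, and the route without its final run in the second. By Lemma 5, the minimum is attained by a route whose body repeats no state. We call such routes *reduced*. There are only finitely many of them.

Whenever we flatten a final run, we also append $q-2$ turns and a new final run of length $0$. The route then keeps the required form, and its cost rises by at most $5-6\max b_z$.

**Lemma 6.**

(a) *The value $f_c(v,\theta)$ is nondecreasing in each toll and in each level.*

(b) *No run of an optimal route has a tail of level $1$.*

(c) *Changing one label, or changing $\theta$, changes $f_c(v,\theta)$ by $O(1)$. Also, $f_c(v,(i,s))$ is $1$-Lipschitz in $s$.*

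(d) *If $\sigma_u=i$ and $b_u=1$, then $f_c(u,i)$ does not depend on $\xi_u$.*

*Proof.* Part (a) is clear. For (b), flattening such a run would lower the cost.

In (c), the Lipschitz property is clear. To change $\theta$, give any final run its ordinary reward, and then append turns and, if needed, a run of length $0$.

Now suppose that the label of $u$ is to change, and take an optimal route. If no traversal has tail $u$, the route is unaffected. Otherwise, flatten the runs, at most two, that contain the first and last traversals with tail $u$. These traversals are now steps from states $(u,i)$ and $(u,j)$. The part of the route between these two states can be closed up by fewer than $q$ turns, so it costs at least $-c$ by Lemma 5. Replace this part by fewer than $q$ turns. Now $u$ is the tail of just one traversal, and that traversal is a step. The new route is available for every label of $u$, and its cost exceeds the original cost by $O(1)$. This proves (c).

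For (d), a reduced optimal route to $(u,i)$ has no step from $(u,i)$. By (b), it has no run with tail $u$. So for every value of $\xi_u$ there is an optimal route whose cost does not involve $\xi_u$. ∎

We use three special labels of each colour:

$$
\alpha_i=(i,0,1),\qquad\beta_i=(i,0,0),\qquad\gamma_i=(i,1,1).
$$

For a function $X$ of the labels, let $X|_{z\leftarrow a}$ be its value after $z$ is given the label $a$. Define

$$
F_c(v,\theta)=f_c(v,\theta)\big|_{v\leftarrow\alpha_{i(\theta)}},\qquad
\partial_zX=\sum_{i\in\mathbb Z_q}\big(X|_{z\leftarrow\gamma_i}-X|_{z\leftarrow\beta_i}\big).
$$

Let $X$ be $f_c(v,\theta)$ or $F_c(v,\theta)$. By Lemma 6(b), $X|_{z\leftarrow\gamma_i}$ does not depend on $i$. By Lemma 6(a), we have $X|_{z\leftarrow\beta_i}\le X\le X|_{z\leftarrow\gamma_i}$ whenever $\sigma_z=i$. Hence $0\le\partial_zX=O(1)$, and

$$
\text{changing the label of }z\text{ changes }X\text{ by at most }\partial_zX.\tag{3}
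$$

Now choose all colours, tolls and levels independently at random, as follows.

* Colours are uniform on $\mathbb Z_q$.
* A level is $0$, is $1$, or is uniform on $(0,1)$, each with probability $1/3$.
* A toll is $0$, is $1$, or is the cube of a uniform variable on $(0,1)$, each with probability $1/3$.

Thus each special label has probability $1/(9q)$, and a toll has density $\frac19\xi^{-2/3}$ on $(0,1)$. Independently of the labels, choose $\theta$ uniformly from $\Theta_0$ or uniformly from $\Theta_1$, each with probability $1/2$. Put

$$
\tau_c(u,v)=\mathbb E\,|F_c(u,\theta)-F_c(v,\theta)|,\qquad I_c(v,z)=\mathbb E\,\partial_zF_c(v,\theta),
$$

$$
\mathcal I(c)=\sum_{vz\in E}\big(I_c(v,z)+I_c(z,v)\big).
$$

Then $\tau_c$ is a pseudometric, $I_c(v,v)=0$, and $0\le\mathcal I(c)=O(|E|)$.

### 3.4 Influence controls the dual weight

**Lemma 7.** *For every $c\in[3,4]$, we have $g(E)\le8\,\mathcal I(c)$ and $\tau_c(E)\lesssim\mathcal I(c)$.*

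*Proof.* We omit the subscript $c$. For an edge $e$, define a shifted index $\theta^e$ and a gain $a(e,\theta)$ as follows.

* If $\theta\in\Theta_0$, put $\theta^e=\theta$ and $a=0$.
* If $\theta=(i,s)$ and $s+g(e)<1$, put $\theta^e=(i,s+g(e))$ and $a=g(e)$.
* If $\theta=(i,s)$ and $s+g(e)\ge1$, put $\theta^e=(i+2,s+g(e)-1)$ and $a=1-s-\frac14$.

The map $\theta\mapsto\theta^e$ preserves the distribution of $\theta$. The third case has probability $g(e)/2$, and

$$
\mathbb E\,a(e,\theta)=\tfrac12\big(\tfrac34g(e)-\tfrac12g(e)^2\big)\ge g(e)/8.
$$

Let $e=vz$. We claim that if $v$ has label $\beta_{i(\theta)}$ and $b_z=1$, then

$$
f(z,\theta^e)\le f(v,\theta)+\ell(e)-a(e,\theta).\tag{4}
$$

In the first case, append a step to an optimal route. In the other two cases, let $P$ be the path of the final run of an optimal route. By Lemma 6(b), $z$ does not lie on $P$, so we can extend this run along $e$. The new tail $v$ has toll and level $0$. In the second case, the reward rises by exactly $g(e)$. In the third case, treat the extended run as an ordinary run, so that its reward rises by at least $1-s$. Then append a final run of length $0$ and colour $i+2$, which costs $2c/q\le\frac14$. This proves (4).

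Given arbitrary labels, apply (4) after relabelling $v$ by $\beta_{i(\theta)}$ and $z$ by $\alpha_{i(\theta^e)}$. By Lemma 6(a) and (3), we obtain

$$
Y_e:=F(z,\theta^e)-F(v,\theta)\le\ell(e)-a(e,\theta)+\partial_zF(v,\theta)+\partial_vF(z,\theta^e).\tag{5}
$$

We have $\mathbb EY_e=\mathbb EF(z,\theta)-\mathbb EF(v,\theta)$, so these expectations sum to zero over any Eulerian edge set. Summing (5) over $E'$ gives $g(E)\le8\mathcal I$.

The expectations also sum to zero over $E$. Moreover, $a(e,\theta)\ge-\frac14$, and it can be negative only in the third case. So (5) and (2) give

$$
\sum_{e\in E}\mathbb E|Y_e|=2\sum_{e\in E}\mathbb E\max(Y_e,0)\lesssim\ell(E)+g(E)+\mathcal I\lesssim\mathcal I.
$$

Finally, Lemma 6(c) gives $\mathbb E|F(z,\theta^e)-F(z,\theta)|\lesssim g(e)$. Hence $\tau(E)\lesssim\mathcal I$. ∎

It remains to prove that $\mathcal I(4)\lesssim\kappa(D)$.

### 3.5 Moving the observer

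**Lemma 8.** *Let $v,o\in V$, let $Z\subseteq V$, and let $k\ge\max(1,|Z|)$. Then*

$$
\sum_{z\in Z}I_c(v,z)\le\sum_{z\in Z}I_c(o,z)+O\big(k^{2/3}\tau_c(v,o)+k^{-2/3}\big).
$$

*Proof.* Let $\chi_z$ be $9q$ if the label of $z$ is some $\gamma_i$, be $-9q$ if it is some $\beta_i$, and be $0$ otherwise. Put $S=\sum_{z\in Z}\chi_z$ and $X=F_c(v,\theta)-F_c(o,\theta)$. Since $\mathbb E\,\partial_zX=\mathbb E[X\chi_z]$, the difference between the two sums is $\mathbb E[XS]$.

The variables $\chi_z$ are independent, bounded and have mean zero. By Hoeffding's inequality, $\mathbb P(|S|>k^{2/3})\le2e^{-\Omega(k^{1/3})}$.

Let $X'$ be the conditional expectation of $|X|$ given $\theta$ and the labels outside $Z$. Then $X'$ is independent of $S$ and has mean $\tau_c(v,o)$. By Lemma 6(c), $|X|\le X'+O(k)$. Therefore

$$
\mathbb E|XS|\le k^{2/3}\tau_c(v,o)+O(k)\big(\tau_c(v,o)+k\big)e^{-\Omega(k^{1/3})},
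$$

which gives the result. ∎

### 3.6 Influence is spread out along an optimal route

Fix $c$ and $\delta$ with $3\le c-\delta<c\le4$. For $i\in\Theta_0$, put

$$
G(u,i)=F_c(u,i)-F_{c-\delta}(u,i),\qquad \Delta(u,v)=\max_{i\in\mathbb Z_q}|G(u,i)-G(v,i)|.
$$

Then $\Delta$ is a random pseudometric. Writing $\tau=\tau_c+\tau_{c-\delta}$, we have

$$
\mathbb E\,\Delta(u,v)\lesssim\tau(u,v).\tag{6}
$$

Fix a vertex $o$. For each $\theta$ and each labelling, choose a reduced optimal route for $f_c(o,\theta)$, breaking ties by a fixed order. Define the *load* $L_z$ of a vertex $z$ as follows.

* If $b_z=1$, then $L_z=\xi_z^{2/3}$ if the route has a step from $(z,\sigma_z)$, and $L_z=0$ otherwise.
* If $b_z<1$, then $L_z$ is the number of runs of the route in which $z$ is the unique tail of largest level.

**Lemma 9.**

(a) *For every $z$, we have $I_c(o,z)\lesssim\mathbb EL_z$.*

(b) *For every $\theta$, every labelling, every $v\in V$, every $R\ge1$ and every $\zeta\in[0,\infty]$,*

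$$
\sum_{z:\ \Delta(z,v)\le RL_z,\ L_z\le\zeta}L_z\ \lesssim\ R\,\delta^{-2}\min(1,\sqrt\zeta).
$$

*Proof.* (a) We may assume that $z\ne o$. Fix $\theta$ and all labels except that of $z$, and write $f=f_c(o,\theta)$. For a fixed colour of $z$, the function $f$ is a minimum of finitely many continuous piecewise linear route costs. As one coordinate varies, the derivative of $f$ almost everywhere equals the derivative of the cost of the chosen optimal route.

Suppose that $z$ has label $(i,\xi,1)$. Then the route has no run with tail $z$, and it has at most one step from $(z,i)$. So the derivative in $\xi$ is $c\,\xi^{-2/3}L_z$. If $z$ has label $(i,0,b)$, the derivative in $b$ is $6L_z$. Hence

$$
f|_{z\leftarrow\gamma_i}-f|_{z\leftarrow\beta_i}
=c\int_0^1L_z\big|_{z\leftarrow(i,\xi,1)}\,\xi^{-2/3}\,d\xi+6\int_0^1L_z\big|_{z\leftarrow(i,0,b)}\,db.
$$

By our choice of the label distribution, $\mathbb E\,\partial_zf\lesssim\mathbb EL_z$. Finally, $I_c(o,z)$ is the conditional expectation of $\partial_zf\ge0$ given that $o$ has label $\alpha_{i(\theta)}$. This event has probability $1/(9q)$, so (a) follows.

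(b) For a state $y$, put $\Gamma(y)=f_c(y)-f_{c-\delta}(y)$. By Lemma 6(c), $|\Gamma-G|=O(1)$. By Lemma 6(d), $\Gamma(z,\sigma_z)=G(z,\sigma_z)$ whenever $b_z=1$.

Define the *slack* of a route from $y$ to $y'$ to be its cost at parameter $c$, minus $f_c(y')-f_c(y)$. Slack is nonnegative and additive. The cost of the route is an affine function of the parameter, with some slope $T\ge0$. Using the same route at parameter $c-\delta$ shows that

$$
\Gamma(y')-\Gamma(y)\ge\delta T-\text{slack}.\tag{7}
$$

Every move in the body of our optimal route has slack zero. So $\Gamma$ is nondecreasing along the body. It rises by at least $\delta\xi_z$ on a step from $(z,\sigma_z)$, and by at least $2\delta/q$ on a run.

Since $q$ is a constant, it suffices to bound the contribution of the vertices $z$ of one colour $i$.

*Vertices of level $1$.* For $j\ge0$, consider the vertices in the sum that have level $1$, positive load, and $2^{-j-1}<\xi_z\le2^{-j}$. Their values $G(z,i)=\Gamma(z,i)$ are pairwise at least $\delta2^{-j-1}$ apart, and all lie within $R2^{-2j/3}$ of $G(v,i)$. So there are $O(R2^{j/3}/\delta)$ of them, and their total load is $O(R2^{-j/3}/\delta)$. The condition $L_z\le\zeta$ forces $2^{-j/3}\lesssim\sqrt\zeta$. Summing over $j$ gives $O(R\delta^{-1}\min(1,\sqrt\zeta))$.

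*Vertices of level less than $1$.* Their loads are integers, so we may assume that $\zeta\ge1$. Consider a run of colour $i$ in the body, going from $y$ to $y'$, and let $z$ be one of its tails. Flattening the run gives a route through $(z,i)$ of slack at most $1$. Applying (7) to the two parts of this route gives

$$
\Gamma(y)-1\le\Gamma(z,i)\le\Gamma(y')+1.
$$

So $G(z,i)$ lies within $O(1)$ of the interval $[\Gamma(y),\Gamma(y')]$. For different runs these intervals have disjoint interiors, and each has length at least $2\delta/q$. Each run contributes at most $1$ to the total load, and at most one run lies outside the body.

It follows that, for all $x\in\mathbb R$ and $A\ge1$, the vertices of colour $i$ and level less than $1$ with $|G(z,i)-x|\le A$ have total load $O(A/\delta)$. In particular, each single load is $O(1/\delta)$. So every such vertex in our sum satisfies $|G(z,i)-G(v,i)|=O(R/\delta)$, and their total load is $O(R/\delta^2)$. ∎

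### 3.7 Completing the proof

Keep $c$, $\delta$ and $\tau$ as above. Let $R\ge1$, and let $\mathcal S$ be any scheme for $E$. Consider an observer $o$ and its loads $L_z$. For each request $(v,Z,o,k,\lambda)$, split $Z\setminus\{o\}$ into three parts.

1. The vertices with $\Delta(z,v)>RL_z$. Each has $L_z\le\Delta(z,v)/R$.
2. The vertices with $\Delta(z,v)\le RL_z$ and $L_z\le\Delta(v,o)$. By Lemma 9(b), their total load is $O\big(R\delta^{-2}\sqrt{\Delta(v,o)}\big)$.
3. The remaining vertices. They satisfy $\Delta(z,o)\le(R+1)L_z$.

By Lemma 9(b), the set of *all* vertices with $\Delta(z,o)\le(R+1)L_z$ has total load $O(R\delta^{-2})$. So the third parts, summed with their weights $\lambda$ over all requests with observer $o$, contribute $O\big(R\delta^{-2}\max_{z\ne o}m(o,z)\big)$. For the second parts, (6) gives

$$
\mathbb E\sqrt{\Delta(v,o)}\lesssim\sqrt{\tau(v,o)}\le k^{2/3}\tau(v,o)+k^{-2/3}.
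$$

Apply Lemmas 8 and 9(a) to each request, and sum with the weights $\lambda$. Since each edge is covered with total weight $1$, we get

$$
\sum_{vz\in E}I_c(v,z)\lesssim\frac{\tau(E)}{R}+R\delta^{-2}\operatorname{price}_\tau(\mathcal S).
$$

The same argument, with a scheme for the reverse of $D$, bounds $\sum_{vz\in E}I_c(z,v)$. Take the infimum over schemes, and use the definition of $\rho$ and (1) with $\eta=\delta^2/R^2$. Then Lemma 7 gives

$$
\mathcal I(c)\lesssim\frac{\tau(E)}{R}+R^5\delta^{-6}\kappa(D)
\lesssim\frac{\mathcal I(c)+\mathcal I(c-\delta)}{R}+R^5\delta^{-6}\kappa(D).
$$

Choosing $R$ to be a sufficiently large absolute constant, we obtain

$$
\mathcal I(c)\le\tfrac1{128}\,\mathcal I(c-\delta)+O\big(\delta^{-6}\kappa(D)\big).
$$

Apply this with $c=3+2^{-j}$ and $\delta=2^{-j-1}$, for $j=0,1,2,\dots$. Since $\mathcal I$ is bounded on $[3,4]$, iteration gives

$$
\mathcal I(4)\lesssim\kappa(D)\sum_{j\ge0}128^{-j}\,64^{j}\lesssim\kappa(D).
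$$

By Lemma 7, $w(E)\le g(E)\lesssim\kappa(D)$. This proves Proposition 3. ∎

## 4. Proof of Proposition 4

Let $E_t$ be the edge set of $D_t$, and call its edges *surviving*. Let $d_t(v)$ be the outdegree of $v$ in $D_t$.

### 4.1 Two properties of the process

Each surviving edge is deleted at rate exactly $1$. Two edges with a common tail are never deleted together, and neither are two edges with a common head. So the survivors in a set of edges with a common tail, or with a common head, form a Markov chain in which single edges disappear at rate $1$ each. Hence **the edges of such a set survive to time $t$ independently, each with probability $e^{-t}$.**

We also need an estimate for common neighbourhoods.

**Lemma 10.** *Let $o\ne z$, and let $A\subseteq N_D^-(o)\cap N_D^-(z)$. Let $X_t$ be the number of $v\in A$ with $vo,vz\in E_t$. Then*

$$
\mathbb E\,2^{X_t}\le\exp\big(\tfrac32e^{-2t}|A|\big).
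$$

*Proof.* Each surviving pair $\{vo,vz\}$ is destroyed at rate $2$, because its edges have a common tail. A cycle destroys at most two pairs, because it enters each of $o$ and $z$ at most once. So at time $s$, the variable $X_s$ drops by $1$ at some rate $a_1$ and by $2$ at some rate $a_2$, where $a_1+2a_2=2X_s$.

For $0\le s\le t$, put $y=y(s)=(1+3e^{2(s-t)})^{1/2}$. Then $y'/y=1-y^{-2}$. The drift of $y^{X_s}$, divided by its value, is

$$
X_s(1-y^{-2})-a_1(1-y^{-1})-a_2(1-y^{-2}).
$$

This is nonpositive, since $1-y^{-1}\ge\frac12(1-y^{-2})$. As $y(t)=2$, we get $\mathbb E\,2^{X_t}\le y(0)^{|A|}=(1+3e^{-2t})^{|A|/2}$. ∎

### 4.2 A deterministic partition of the edges

We separate the edges whose heads have many comparable in-neighbours from those whose heads have few.

For each $K\in\{1,2,4,\dots\}$, let $V_K=\{v:K\le d_0(v)<2K\}$. Let $H_{K,-1}$ be the set of edges of $D$ with tail in $V_K$. With respect to a set $H\subseteq H_{K,-1}$, a vertex of $V_K$ has *rank* $M\in\{1,2,4,\dots\}$ if its outdegree in $H$ lies in $[M,2M)$. It has rank $0$ if this outdegree is $0$.

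For $i=0,1,2,\dots$, put $k_i=Ke^{-i}$, and obtain $H_{K,i}$ from $H_{K,i-1}$ as follows. Go through the powers of two $M$ with $e^i\le M\le K$ in decreasing order. While some vertex $z$ receives at least one but fewer than $e^ik_i^{1/20}$ current edges from vertices of current rank $M$, discard these edges.

From the moment we start to process $M$, no vertex acquires rank $M$ during stage $i$. So each $z$ is treated at most once for each pair $(i,M)$. Also, processing smaller ranks does not affect the vertices of rank $M$. This gives the following two properties.

**(H1)** If $M\ge e^i$, then every vertex receives either no edges or at least $e^ik_i^{1/20}$ edges of $H_{K,i}$ from vertices of rank $M$.

**(H2)** If $k_i\ge1$, then the number of edges of $H_{K,-1}\setminus H_{K,i}$ entering any one vertex is at most

$$
\sum_{h=0}^{i}e^hk_h^{1/20}(1+\log_2k_h)\lesssim\sum_{h=0}^ie^hk_h^{1/10}\lesssim e^ik_i^{1/10}.
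$$

For $v\in V_K$ and $t\ge0$, put

$$
k_t(v)=Ke^{-t},\qquad j_t(v)=e^{-t}\cdot\big(\text{rank of }v\text{ in }H_{K,\lfloor t\rfloor}\big).
$$

For isolated vertices of $D$, let both be $0$. These functions are deterministic, and both $e^tk_t(v)$ and $e^tj_t(v)$ are nonincreasing in $t$.

Put $k_*=A_0\eta^{-8}$, where $A_0$ is a sufficiently large absolute constant. Define

$$
\psi(x)=\begin{cases}\min(x,1),&0\le x<k_*,\\ x^{-1/40},&x\ge k_*.\end{cases}
$$

We will prove that, for every $t\geq 0$,

$$
\mathbb E\,\rho^+(D_t,\eta)\lesssim\sum_v\Big(e^{-t}+\psi(k_t(v))+\psi(j_t(v))\Big)+\mathbb E\sum_{u:\,d_t(u)>0}d_t(u)^{-7/8}.\tag{8}
$$

This implies Proposition 4. Indeed, if $e^tx(t)$ is nonincreasing, then $x(t)$ spends time at most $\ln2$ in each interval $[2^a,2^{a+1})$ with $a\in\mathbb Z$. Hence $\int_0^\infty\psi(x(t))\,dt\lesssim\log k_*$. Also, $d_t(u)$ spends expected time $1/d$ at each value $d$ with $1\le d\le d_0(u)$. So the last term of (8) has integral at most $n\sum_{d\ge1}d^{-15/8}=O(n)$.

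### 4.3 Proof of (8)

Fix $t$, and write $H_K=H_{K,\lfloor t\rfloor}$ and $B_K=H_{K,-1}\setminus H_K$. Given $D_t$ and an arbitrary pseudometric $\tau$, we construct a scheme for $E_t$ of price at most $\eta\tau(E_t)+Y$. The random variable $Y$ will not depend on $\tau$, and $\mathbb EY$ will satisfy the bound in (8). Since then $\rho^+(D_t,\eta)\le Y$, this suffices. We treat three kinds of edges separately and add the prices.

**Edges at vertices of small degree.** If $k_t(v)<k_*$, cover all surviving out-edges of $v$ by one trivial request. If $v\in V_K$ and $j_t(v)<k_*\le k_t(v)$, do the same for its surviving out-edges in $H_K$. A request is needed only if some such edge survives. So the expected prices are $O(\psi(k_t(v)))$ and $O(\psi(j_t(v)))$, respectively.

From now on we consider only classes $V_K$ with $k:=Ke^{-t}\ge k_*$.

**The remaining edges of $H_K$.** Fix a rank $M$ with $j:=Me^{-t}\ge k_*$, and let $U$ be the set of vertices of $V_K$ that have rank $M$ in $H_K$. Note that $j\le k$. For $v\in U$, let $Z_v=\{z:vz\in H_K\cap E_t\}$.

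By Chernoff's bound, $|Z_v|<j/2$ with probability at most $e^{-j/8}$. In that case, cover these edges by a trivial request. Otherwise, use the requests

$$
\big(v,\ Z_v,\ o,\ |Z_v|,\ 1/|Z_v|\big),\qquad o\in Z_v.
$$

Their contribution to the second sum in the price is at most

$$
(j/2)^{-1/3}\sum_{o\in Z_v}\tau(v,o)+(j/2)^{-2/3}.
$$

Summed over all $K$, $M$ and $v$, the terms involving $\tau$ total at most $(k_*/2)^{-1/3}\tau(E_t)\le\frac\eta2\tau(E_t)$.

For our fixed $K$ and $M$, the first sum in the price of these requests is at most $\frac2j\sum_oX_o$, where

$$
X_o=\max_{z\ne o}\big|\{v\in U:o,z\in Z_v\}\big|.
$$

Let $m_o$ be $e^{-t}$ times the number of edges of $H_K$ from $U$ to $o$. Then $\sum_om_o\le2j|U|$. If $m_o=0$, then $X_o=0$. Otherwise, (H1) gives $m_o\ge k^{1/20}/e$.

For $z\ne o$, put $\mu_z=e^{-2t}|\{v\in U:vo,vz\in H_K\}|$. Then $\mu_z\le e^{-t}m_o$ and $\sum_z\mu_z\le2jm_o$. By Lemma 10,

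$$
\mathbb E\,2^{X_o}\le1+\sum_{z\ne o}\big(e^{3\mu_z/2}-1\big)\le1+3jm_o\exp\big(\tfrac32e^{-t}m_o\big).
$$

So for $m_o>0$, Jensen's inequality gives

$$
\mathbb EX_o\lesssim e^{-t}m_o+\log(2+km_o)\lesssim m_o\big(e^{-t}+k^{-1/40}\big).
$$

Hence, apart from the terms involving $\tau$, the expected price for $U$ is $O\big(|U|(e^{-t}+\psi(k)+\psi(j))\big)$, as required.

**The edges of $B_K$.** Now let $U=\{v\in V_K:k/2\le d_t(v)\le4k\}$. By Chernoff's bound, each vertex of $V_K$ lies outside $U$ with probability at most $2e^{-k/8}$.

Call a vertex *crowded* if more than $k^{1/8}$ surviving edges of $B_K$ enter it. Given that an edge of $B_K$ survives, the number of other surviving edges of $B_K$ with the same head is binomial. By (H2), its mean is $O(k^{1/10})$. So the head is crowded with conditional probability $O(k^{-2})$.

Cover each surviving edge of $B_K$ with a crowded head by its own trivial request. For each $v\in V_K\setminus U$, cover its other surviving out-edges in $B_K$ by one trivial request. The expected total price of these requests is $O(|V_K|/k)$.

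For $v\in U$, let $Z_v$ be the set of heads of its surviving out-edges in $B_K$ that are still uncovered. Each vertex lies in at most $k^{1/8}$ of these sets. Put $r=k^{-3/4}$, and choose a maximal set $N\subseteq U$ whose elements are at pairwise $\tau$-distance greater than $r$. For each $v\in U$, choose $o(v)\in N$ with $\tau(v,o(v))\le r$, and use the request $(v,Z_v,o(v),4k,1)$. These requests have total price at most

$$
k^{1/8}|N|+O\big(k^{-1/12}|V_K|\big).\tag{9}
$$

It remains to bound $|N|$. For $o\in N$ and $0\le s\le r/2$, let

$$
S(o,s)=\{u:\ d_t(u)>0,\ \tau(o,u)\le s\}.
$$

Balls with different centres are disjoint. There are two types of centre.

Suppose first that, for every $s\in[0,r/2]$, at least $k/4$ edges of $D_t$ leave $S(o,s)$. An edge $uv$ leaves balls around at most one centre, and it does so for a set of radii of measure at most $\tau(u,v)$. Integrating over $s$, we see that the number of centres of this type is at most $8\tau(E_t)/(kr)=8k^{-1/4}\tau(E_t)$.

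Otherwise, fewer than $k/4$ edges leave some ball $S=S(o,s)$. Since there are no parallel edges, every $u\in S$ has $d_t(u)\le|S|+k/4$. Taking $u=o$ gives $|S|\ge k/4$. So $d_t(u)+k\le6|S|$ for all $u\in S$, and therefore $1\le\sum_{u\in S}6/(d_t(u)+k)$.

Combining the two types gives

$$
k^{1/8}|N|\le8k^{-1/8}\tau(E_t)+6\sum_{u:\,d_t(u)>0}\frac{k^{1/8}}{d_t(u)+k}.
$$

Now sum over $K$. The values $k=Ke^{-t}\ge k_*$ form a geometric progression with ratio $2$. So the first terms total $O(k_*^{-1/8})\,\tau(E_t)$, which is at most $\frac\eta2\tau(E_t)$ by our choice of $A_0$. The second terms total $O\big(\sum_{u:\,d_t(u)>0}d_t(u)^{-7/8}\big)$. The remaining term of (9), and the expected price of the trivial requests, are $O(|V_K|\psi(k))$.

Every surviving edge is now covered with total weight $1$. The terms involving $\tau$ sum to at most $\eta\tau(E_t)$. The other terms do not depend on $\tau$, and their expectation satisfies the bound in (8). This proves (8), and with it Proposition 4 and Theorem 1. ∎
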